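# Periodic Covers and Proper Actions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a two-generator group of cohomological dimension 2 relative to its finite subgroups which has no finite dimensional classifying space for proper actions. This disproves a conjecture of Nucinkis. The group also has Mackey cohomological dimension 2 and asymptotic dimension 1. Every non-elementary cubulated hyperbolic group has a quotient with these dimensions.

**Table of contents**

§1 Introduction

§2 Dimensions of proper actions

§3 Periodic covers

§4 Fillings

§5 Affine actions and walls

§6 Trees

§7 The construction

§8 Open problems

## §1 Introduction

A group has a finite dimensional classifying space if and only if its cohomological dimension is finite. For groups with torsion both conditions fail, and one turns to the classifying space for proper actions $\underline EG$. Let $gd\,G$ denote the least dimension of a model for this space. It is an old problem to recognize the finiteness of $gd\,G$ in terms of $\mathbf ZG$-modules.

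Nucinkis proposed an answer in [N]. She considered resolutions of $\mathbf Z$ which split over all finite subgroups, and the corresponding dimension $\mathfrak Fcd\,G$. Her conjecture is the following: *$\mathfrak Fcd\,G$ is finite if and only if $gd\,G$ is finite.* Between these two numbers lies the Mackey cohomological dimension of Martínez-Pérez and Nucinkis [M-N]:
$$\mathfrak Fcd\,G\le Mcd\,G\le gd\,G .$$

The conjecture holds when the lengths of chains of finite subgroups are bounded; see [K-M], [Lü], [N], [M-N]. Gandini and Nucinkis [G-N] constructed finite dimensional models for some classes of groups with unbounded torsion. In the other direction, Leary and Nucinkis [L-N] showed that the difference $gd\,G-\mathfrak Fcd\,G$ can be arbitrarily large, and Leary and Petrosyan [L-P] gave cocompact examples. In all these examples both dimensions are finite.

We show that the conjecture is false, and that it remains false with $Mcd$ in place of $\mathfrak Fcd$. Namely, *there is a residually finite two-generator group $G$ with*
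$$\mathfrak Fcd\,G=Mcd\,G=2,\qquad as\dim G=1,\qquad gd\,G=\infty .$$

The upper bounds come from large scale dimension theory. At every scale the group $G$ has uniformly bounded covers of multiplicity two. These covers are not invariant under $G$, but for arbitrarily large primes $\ell$ they can be chosen invariant under a subgroup whose index is a power of $\ell$. For a cohomology theory with transfers, two such covers with different primes are as good as one invariant cover. The dimension of $\underline EG$ also depends on coefficients without transfers, and so it is free to be infinite.

The construction relies on the work of Wise [W] and of Agol, Groves and Manning [A], [A-G-M1], [A-G-M2] on fillings of special groups. The lower bound uses a familiar Helly type argument, which was applied to produce groups with strong fixed point properties in [ABJLMS]. Combining transfers with reductions of crystallographic groups modulo large primes goes back to Farrell and Hsiang [F-H].

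In §2 we recall the definitions and give a lower bound for $gd$.

In §3 we estimate $Mcd$ by means of periodic covers.

In §4 we make a given quasiconvex subgroup finite without leaving a suitable class of hyperbolic groups.

In §5 we show that a group of this class has subgroups of $\ell$-power index which split, for all large primes $\ell$. This is the main new step.

In §6 we extract from a splitting the subgroups needed for the lower bound.

In §7 we prove the main theorem, and §8 lists some questions.

## §2 Dimensions of proper actions

A $G$-set or a $G$-CW complex is called *proper* if its stabilizers are finite. A proper $G$-CW complex $E$ is a *model for $\underline EG$* if the fixed set $E^F$ is contractible for every finite subgroup $F$.

EXAMPLE. Let $\mathcal S$ be the set of nonempty finite subsets of $G$, ordered by inclusion. For a finite subgroup $F$ the poset $\mathcal S^F$ is nonempty and closed under unions. Hence the order complex $|\mathcal S|$ is a model for $\underline EG$.

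DEFINITION [N]. $\mathfrak Fcd\,G\le n$ if there is an exact sequence of $\mathbf ZG$-modules
$$0\to P_n\to\dots\to P_0\to\mathbf Z\to0$$
which splits over every finite subgroup, and in which each $P_i$ is a summand of a direct sum of modules induced from finite subgroups.

A *Mackey functor* $M$ assigns an abelian group $M(S)$ to every proper $G$-set $S$ with finitely many orbits. To a $G$-map $f$ it assigns a contravariant homomorphism $f^*$ and a covariant homomorphism $f_*$. Disjoint unions go to direct sums, and the two kinds of homomorphisms commute in pull-back squares.

For an arbitrary proper $G$-set we define $M(S)$ as the product over the orbits. Then $f^*$ is always defined, and $f_*$ is defined when $f$ is finite-to-one. If $Y$ is the order complex of a proper $G$-poset and $Y_n$ is its set of $n$-simplices, then the face maps turn the groups $M(Y_n)$ into a cochain complex. Its cohomology is the Bredon cohomology $H^*_G(Y;M)$, which is an invariant of $G$-homotopy.

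DEFINITION [M-N]. $Mcd\,G\le n$ if $H^k_G(\underline EG;M)=0$ for all $k>n$ and all Mackey functors $M$.

The next two facts are known. We include the short proofs.

**Proposition 2.1.** $\mathfrak Fcd\,G\le Mcd\,G$.

*Proof.* Let $Mcd\,G=n<\infty$, let $C_*$ be the chain complex of $|\mathcal S|$, and let $B=\partial C_{n+1}$. The rule $S\mapsto Hom_G(\mathbf ZS,B)$ defines a Mackey functor, with $f_*$ given by summation over fibers. Hence $H^{n+1}(Hom_G(C_*,B))=0$.

So the cocycle $\partial:C_{n+1}\to B$ is a coboundary. This means that there is an equivariant retraction $C_n\to B$. Therefore
$$0\to C_n/B\to C_{n-1}\to\dots\to C_0\to\mathbf Z\to 0$$
is a direct summand of the augmented complex $C_*$. The latter splits over every finite subgroup $F$, since $|\mathcal S|$ is $F$-equivariantly contractible. ∎

**Proposition 2.2.** *Let $A_1,\dots,A_n$, $n\ge3$, be subgroups of $G$. Assume that any $n-1$ of them generate a finite group and that all $n$ generate an infinite group. Then $gd\,G\ge n-1$.*

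*Proof.* Let $E$ be a model for $\underline EG$ and let $Z$ be the union of the subcomplexes $E^{A_j}$. The intersection of all these subcomplexes is empty, and the intersection of any smaller nonempty collection is contractible. By the nerve theorem $Z$ is homotopy equivalent to $S^{n-2}$. Since $E$ is contractible, $H_{n-1}(E,Z)\neq0$. Hence $\dim E\ge n-1$. ∎

## §3 Periodic covers

Let $G$ be a finitely generated group with a left invariant word metric.

DEFINITION. An *$(r,d)$-cover* of $G$ is a uniformly bounded cover of multiplicity $\le d+1$ such that every ball of radius $r$ lies in one of its members.

Thus $as\dim G\le d$ means that $(r,d)$-covers exist for all $r$.

DEFINITION. Let $\ell$ be a prime. A subgroup $K\subset G$ is *$\ell$-affine* if it is the stabilizer of a point for a transitive action of $G$ by affine maps on a finite dimensional vector space over $\mathbf F_\ell$. A cover of $G$ is *$\ell$-periodic* if it is invariant under left translations by some $\ell$-affine subgroup.

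**Lemma 3.1.** *Let $G$ act by affine maps on $V=\mathbf F_\ell^k$. Let $Y$ be the order complex of a $G$-poset whose stabilizers are finite of order prime to $\ell$, and let $p:V\times Y\to Y$ be the projection. Then for every Mackey functor $M$ the kernel of*
$$p^*:H^*_G(Y;M)\to H^*_G(V\times Y;M)$$
*is annihilated by a power of $\ell$.*

*Proof.* The face maps form pull-back squares with $p$. Hence $p_*$ is a cochain map, and so is $t=p_*p^*$.

Let $G/F$ be an orbit of simplices of $Y$. The group $M(G/F)$ is a module over the Burnside ring $A(F)$: a finite $F$-set $W$ acts as $q_*q^*$, where $q:G\times_FW\to G/F$ is the projection. Since $G\times_FV\cong V\times G/F$, the map $t$ acts on $M(G/F)$ as the class $[V]\in A(F)$.

A subgroup $L\subset F$ has order prime to $\ell$, so it fixes the barycenter of any of its orbits in $V$. Hence $V^L$ is a nonempty affine subspace, and $|V^L|\in\{1,\ell,\dots,\ell^k\}$. The ring homomorphisms $W\mapsto|W^L|$, $L\subset F$, separate the elements of $A(F)$. Therefore $\prod_{j=0}^k([V]-\ell^j)=0$ in $A(F)$, and
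$$\prod_{j=0}^k(t-\ell^j)=0$$
on all cochains. If $p^*\xi=0$ for a cohomology class $\xi$, then $t\xi=0$, and this identity gives $\ell^{k(k+1)/2}\xi=0$. ∎

In the next proof we use an equivariant form of the anti-Čech approximation by nerves; see [Ro] and [Dr, §6].

**Theorem 3.2.** *Assume that for every $r$ there are infinitely many primes $\ell$ such that $G$ has an $\ell$-periodic $(r,d)$-cover. Then $Mcd\,G\le d+1$.*

*Proof.* Let $\mathcal S_r\subset\mathcal S$ consist of the sets of diameter $\le r$, and let $E_r=|\mathcal S_r|$. Fix a Mackey functor $M$. We claim that for every $r$ there is $s\ge r$ such that the restriction
$$H^n_G(E_s;M)\to H^n_G(E_r;M)$$
is zero for all $n>d$.

The stabilizer of a set $\sigma\in\mathcal S_r$ acts freely on $\sigma$. So its order is at most the cardinality of a ball of radius $r$. Choose two different primes $\ell,\ell'$ exceeding this number for which there are an $\ell$-periodic $(r,d)$-cover $\mathcal U$ and an $\ell'$-periodic $(r,d)$-cover $\mathcal U'$. Let $s\ge r$ bound the diameters of the members of both covers.

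Let $K$ be an $\ell$-affine subgroup preserving $\mathcal U$, and let $V=G/K$. Let $\mathcal N$ be the poset of nonempty subfamilies of $\mathcal U$ with nonempty intersection. It is a proper $K$-poset, and $\dim|\mathcal N|\le d$. We define order reversing $K$-maps $a:\mathcal S_r\to\mathcal N$ and $b:\mathcal N\to\mathcal S_s$ by
$$a(\sigma)=\{U\in\mathcal U\mid\sigma\subset U\},\qquad b(\tau)=\bigcap_{U\in\tau}U .$$
Since $\sigma\subset ba(\sigma)$, the inclusion $E_r\to E_s$ is $K$-homotopic to a map which factors through $|\mathcal N|$.

Now apply the functor $G\times_K(-)$, and note that $G\times_KE_r\cong V\times E_r$. We find that the inclusion $V\times E_r\to V\times E_s$ factors, up to $G$-homotopy, through a proper $G$-complex of dimension $\le d$. Hence it induces zero on $H^n_G(-;M)$ for $n>d$.

Let $n>d$, and let $\xi\in H^n_G(E_r;M)$ be the restriction of a class on $E_s$. By the above, $\xi$ pulls back to zero on $V\times E_r$. By Lemma 3.1 it is annihilated by a power of $\ell$. In the same way it is annihilated by a power of $\ell'$. Hence $\xi=0$, which proves the claim.

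By the claim, both $\lim$ and $\lim^1$ of the inverse sequence $\{H^n_G(E_r;M)\}_r$ vanish for $n>d$. The Milnor sequence
$$0\to{\lim}^1H^{n-1}_G(E_r;M)\to H^n_G(|\mathcal S|;M)\to\lim H^n_G(E_r;M)\to0$$
shows that the middle group is zero for $n>d+1$. ∎

## §4 Fillings

A group is called *special* if it is the fundamental group of a compact special cube complex [H-W]. We denote by $\mathcal C$ the class of non-elementary hyperbolic groups which are virtually special and have no nontrivial finite normal subgroup.

By the results of Haglund and Wise [H-W], every quasiconvex subgroup of a group $\Gamma\in\mathcal C$ is separable. In particular $\Gamma$ is residually finite. Moreover, a quasiconvex subgroup of a special hyperbolic group is a retract of a subgroup of finite index.

The *height* of a subgroup $H\subset\Gamma$ is the largest number of distinct cosets $g_iH$ such that $\bigcap g_iHg_i^{-1}$ is infinite. Finite subgroups have height $0$, and an infinite subgroup which is normal or of finite index has height equal to its index. Quasiconvex subgroups of hyperbolic groups have finite height [GMRS].

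Let $\Gamma\in\mathcal C$ be hyperbolic relative to a finite family $\mathcal P$ of quasiconvex subgroups. For a normal subgroup $N\subset\Gamma$ of finite index we put
$$\Gamma_N=\Gamma/\langle\langle N\cap P\mid P\in\mathcal P\rangle\rangle .$$
The kernel of $\Gamma\to\Gamma_N$ lies in $N$. We say that a statement holds *for deep $N$* if it holds for all $N$ contained in some fixed subgroup of finite index.

By separability, for deep $N$ the groups $N\cap P$ avoid any prescribed finite subset of $\Gamma\setminus\{1\}$ and lie in any prescribed finite index subgroups of the groups $P$. The hypotheses on the filling kernels in the next two theorems are met under conditions of this kind, so we state the theorems for deep $N$.

**Theorem 4.1** (Agol, Groves, Manning). *Let $H\subset\Gamma\in\mathcal C$ be quasiconvex of height $h\ge1$. Then $\Gamma$ is hyperbolic relative to a finite family $\mathcal P$ of infinite quasiconvex subgroups such that:*

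(1) *every $P\in\mathcal P$ has a subgroup of finite index which is conjugate into $H$;*

(2) *for deep $N$ the group $\Gamma_N$ is hyperbolic, and the image of $H$ in it is quasiconvex of height less than $h$.*

Here $\mathcal P$ is the peripheral structure induced by the malnormal core of $H$. See the Appendix to [A] (Theorems A.36 and A.40 in the numbering of the arXiv version), and [A-G-M1] for the torsion free case.

**Theorem 4.2** (Malnormal Special Quotient Theorem [W], [A-G-M2, Corollary 2.8]). *If $\Gamma\in\mathcal C$ is hyperbolic relative to $\mathcal P$, then $\Gamma_N$ is virtually special for deep $N$.*

We also need the following facts about relatively hyperbolic groups.

**Theorem 4.3.** *Let $\Gamma$ be a non-elementary group which is hyperbolic relative to a finite family $\mathcal P$ of proper subgroups.*

(1) [A-M-O, §3], [O1]. *If $\Gamma$ has no nontrivial finite normal subgroup, then there is an element $\gamma$ of infinite order such that $\Gamma$ is hyperbolic relative to $\mathcal P\cup\{\langle\gamma\rangle\}$.*

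(2) [O2]. *There is a finite subset of $\Gamma\setminus\{1\}$ with the following property. If normal subgroups $N_P\subset P$, $P\in\mathcal P$, avoid it, then the groups $P/N_P$ embed in $\Gamma/\langle\langle N_P\mid P\in\mathcal P\rangle\rangle$, and this quotient is hyperbolic relative to them.*

The next statement is a form of Wise's Special Quotient Theorem [W] in which the quotient is kept in the class $\mathcal C$.

**Proposition 4.4.** *Let $\Gamma\in\mathcal C$, let $H$ be a quasiconvex subgroup of infinite index, and let $N_0$ be a normal subgroup of finite index. Then there is an epimorphism $\pi:\Gamma\to\bar\Gamma$ such that $\bar\Gamma\in\mathcal C$, $\ker\pi\subset N_0$ and $\pi(H)$ is finite.*

*Proof.* We use induction on the height $h$ of $H$. For $h=0$ take the identity map.

Let $h\ge1$ and let $\mathcal P$ be as in Theorem 4.1. Its members have infinite index, so we can choose $\gamma$ as in Theorem 4.3(1). Take a deep $N\subset N_0$. Since $\Gamma$ is residually finite and $H$ is separable of infinite index, we may assume that $\Gamma/N$ is not abelian and that $[\Gamma:HN]>h$. By Theorems 4.1 and 4.2 the group $\Gamma_N$ is hyperbolic and virtually special, and the image $H'$ of $H$ is quasiconvex of height less than $h$.

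We show that $\Gamma_N\in\mathcal C$. Apply Theorem 4.3(2) to the family $\mathcal P\cup\{\langle\gamma\rangle\}$, with the trivial kernel in $\langle\gamma\rangle$. For deep $N$ the image $Z$ of $\langle\gamma\rangle$ is an infinite cyclic peripheral subgroup of $\Gamma_N$. Hence $Z\cap gZg^{-1}$ is infinite only for $g\in Z$.

A finite normal subgroup of $\Gamma_N$ commutes with a finite index subgroup of $Z$. So it lies in $Z$ and is trivial. If $\Gamma_N$ were virtually cyclic, then all the intersections $Z\cap gZg^{-1}$ would be infinite, and $\Gamma_N=Z$. This is impossible, since $\Gamma_N$ maps onto $\Gamma/N$.

The index of $H'$ is at least $[\Gamma:HN]>h$. If it were finite, it would be equal to the height of $H'$, which is less than $h$. So $H'$ has infinite index. Now apply the induction assumption to $\Gamma_N$, to $H'$ and to the image of $N_0$. ∎

## §5 Affine actions and walls

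**Lemma 5.1.** *Let $\Gamma\in\mathcal C$ and let $D\subset\Gamma\setminus\{1\}$ be finite. Then for every sufficiently large prime $\ell$ there is an $\ell$-affine subgroup of $\Gamma$ disjoint from $D$.*

*Proof.* First we find a normal subgroup $N$ of finite index such that every $g\in D$ acts nontrivially on $H_1(N;\mathbf Q)$ by conjugation.

For an element $\gamma$ of infinite order let $E(\gamma)$ be the stabilizer of its pair of fixed points in $\partial\Gamma$. The intersection of all the groups $E(\gamma)$ is a normal elementary subgroup. Since $\Gamma$ is non-elementary, it is finite, and hence trivial. So for $g\in D$ we can choose $\gamma$ with $g\notin E(\gamma)$.

Then $\gamma$ and $g\gamma g^{-1}$ have no common fixed point in $\partial\Gamma$. For a suitable large $m$, the elements $x=\gamma^m$ and $gxg^{-1}$ freely generate a quasiconvex subgroup which lies in a special subgroup of finite index. This free group is a retract of a subgroup $N_g\subset\Gamma$ of finite index.

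Let $N$ be a normal subgroup of finite index contained in all $N_g$, $g\in D$. Fix $g$ and the corresponding $x$, and take $s>0$ with $x^s\in N$. The retraction shows that $x^s$ and $gx^sg^{-1}$ are linearly independent in $H_1(N;\mathbf Q)$. So $g$ acts nontrivially.

Let $L$ be $H_1(N;\mathbf Z)$ modulo torsion, and let $V=L/\ell L$. We take $\ell$ so large that $\ell>|D|$, $\ell>[\Gamma:N]$, and every $g\in D$ acts nontrivially on $V$. The quotient of $\Gamma$ by the kernel of $N\to V$ is an extension with kernel $V$ and quotient $\Gamma/N$. These two groups have coprime orders, so the extension is a semidirect product $V\rtimes\Gamma/N$. This gives a transitive affine action of $\Gamma$ on $V$, whose linear part is the action by conjugation.

Every $g\in D$ has nontrivial linear part, and hence fixes at most $|V|/\ell$ points. Since $|D|<\ell$, some point is fixed by no element of $D$. Its stabilizer is the required subgroup. ∎

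DEFINITION. Let $K\subset\Gamma$ have finite index. A $K$-tree $T$ is *admissible* if

(1) $T$ has at least one edge and no vertices of valence one;

(2) $K$ acts without inversions and with finitely many orbits of edges;

(3) the edge stabilizers are quasiconvex and of infinite index.

**Proposition 5.2.** *Let $\Gamma\in\mathcal C$ be given a word metric and let $r>0$. Then for every sufficiently large prime $\ell$ there are an $\ell$-affine subgroup $K\subset\Gamma$, an admissible $K$-tree $T$, and subsets $U_u\subset\Gamma$ indexed by the vertices $u$ of $T$, such that*

(1) *$kU_u=U_{ku}$ for $k\in K$;*

(2) *every element of $\Gamma$ belongs to $U_u$ for at most two vertices $u$;*

(3) *every ball of radius $r$ lies in some $U_u$;*

(4) *the stabilizer $K_u$ has finitely many orbits in $U_u$.*

*Proof.* A virtually special hyperbolic group acts properly and cocompactly on a CAT(0) cube complex ([W]; see also [B-W]). Let $X$ be such a complex for $\Gamma$. Since $\Gamma$ is infinite, there is a hyperplane $Y$ such that both of its halfspaces contain points arbitrarily far from $Y$ [C-S, §3]. Let $C$ be the stabilizer of one of these halfspaces. It acts cocompactly on the convex set $Y$. Hence it is quasiconvex and has infinite index.

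Fix $x_0\in X$ and choose $R>0$ such that $d(x_0,gx_0)\le R$ for all $g$ of length $\le r$. Consider the set
$$B=\{g\in\Gamma\setminus C\mid d(gY,Y)\le2R\}.$$
Since the action is proper and $C$ is cocompact on $Y$, this set is a finite union of double cosets $Cg_jC$ with $g_j\notin C$. By separability there is a normal subgroup $N$ of finite index with $g_j\notin CN$ for all $j$. Then $N\cap B=\emptyset$.

Proposition 4.4 gives an epimorphism $\pi:\Gamma\to\bar\Gamma\in\mathcal C$ with $\ker\pi\subset N$ and with $\pi(C)$ finite. The set $D=\pi(B)$ is finite and does not contain $1$. By Lemma 5.1, for all large $\ell$ there is an $\ell$-affine subgroup of $\bar\Gamma$ disjoint from $D$. Its preimage $K$ is $\ell$-affine in $\Gamma$, and $K\cap B=\emptyset$.

Thus distinct hyperplanes of the family $KY$ are more than $2R$ apart, and no element of $K$ interchanges the two sides of one of them. Let $T$ be the tree dual to this family. Its edges are the hyperplanes of $KY$, and its vertices are the components of the complement of their union. There is one orbit of edges, and the stabilizer of the edge $Y$ is $K\cap C$.

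Since $K$ acts cocompactly on $X$, every point of $X$ is within a bounded distance from a member of $KY$. By the choice of $Y$, each of its halfspaces therefore contains another member of $KY$. So $T$ has no vertices of valence one, and it is admissible.

Let $X_u$ be the closure of the component $u$. We put
$$U_u=\{g\in\Gamma\mid d(gx_0,X_u)\le R\}.$$
Property (1) is clear. A closed ball of radius $R$ in $X$ is connected and meets at most one member of $KY$. So it meets at most two of the sets $X_u$, which gives (2). If $gx_0\in X_u$, then the ball of radius $r$ about $g$ lies in $U_u$, which gives (3).

Finally, by (2) the group $K$ has at most $2[\Gamma:K]$ orbits on the set of pairs $(g,u)$ with $g\in U_u$. This implies (4). ∎

REMARK. The quotient $\bar\Gamma$ is auxiliary. It serves only to turn the set $B$, which is usually infinite, into a finite set to which Lemma 5.1 applies.

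## §6 Trees

**Proposition 6.1.** *Let $K$ be a subgroup of finite index in $\Gamma\in\mathcal C$, let $T$ be an admissible $K$-tree, and let $n\ge3$. Then there are subgroups $H,A_1,\dots,A_n\subset\Gamma$ such that*

(1) *$H$ is quasiconvex and has infinite index;*

(2) *every vertex stabilizer $K_u$ has a subgroup of finite index which is conjugate into $H$;*

(3) *any $n-1$ of the groups $A_j$ generate a conjugate of $H$;*

(4) *all the groups $A_j$ together generate a subgroup of finite index in $\Gamma$.*

*Proof.* The tree $T$ is not a line. Otherwise the stabilizer of an edge would be the kernel of the action. Being normal, quasiconvex and of infinite index in $K$, it would be finite, and $K$ would be virtually cyclic. Hence some vertex has valence at least three.

Choose a vertex in every $K$-orbit. At each chosen vertex select three outgoing edges, or two if the valence is two. Suppose that $e$ and $e'=ke$, $k\in K$, are different selected edges at the same vertex. Then $k\notin K_e$. The edge stabilizers are separable, so there is a normal subgroup $K_1\subset K$ of finite index with $k\notin K_1K_e$ in each of these finitely many cases.

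Then the selected oriented edges at each chosen vertex lie in different $K_1$-orbits. Since $K_1$ is normal, the same holds for their $K$-translates. So in the finite connected graph $\Theta=K_1\backslash T$ all valences are at least two, and some valence is at least three. Hence $\chi(\Theta)<0$, and there are two different edges $e,f$ of $\Theta$ outside a maximal tree.

Let $K_2$ be the kernel of the composition $K_1\to\pi_1\Theta\to\mathbf Z/n$, where the second map counts passages through $f$ with signs. Then $\Theta'=K_2\backslash T$ is the corresponding $n$-fold cyclic cover of $\Theta$. Let $e_1,\dots,e_n$ be the lifts of $e$. The graph $\Theta'$ remains connected after all of them are deleted, because $\Theta\setminus e$ is connected and contains a loop passing through $f$ once.

Therefore $K_2$ is a multiple HNN extension of a group $A_0$, with stable letters $t_1,\dots,t_n$ corresponding to the edges $e_j$. We put
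$$A_j=\langle A_0,t_j\rangle,\qquad H_j=\langle A_i\mid 1\le i\le n,\ i\ne j\rangle,\qquad H=H_1 .$$
The groups $A_1,\dots,A_n$ generate $K_2$, which gives (4).

Let $T_j$ be the forest obtained from $T$ by deleting the open edges which lie over $e_j$. The group $K_2$ permutes its components transitively, and $H_j$ is the stabilizer in $K_2$ of one of them. The group $K_1$ normalizes $K_2$ and permutes the forests $T_j$ transitively. So all the groups $H_j$ are conjugate, which gives (3). Every vertex $u$ lies in a component of $T_1$, so $K_u\cap K_2$ is conjugate into $H$. This gives (2).

Finally, $K_2$ is an HNN extension of $H$ over a quasiconvex subgroup. Hence $H$ has infinite index, and it is quasiconvex by [Bo, Proposition 1.2]. ∎

## §7 The construction

**Theorem 7.1.** *Let $\Gamma$ be a non-elementary hyperbolic group which acts properly and cocompactly on a CAT(0) cube complex. Then $\Gamma$ has an infinite residually finite quotient $G$ such that*
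$$as\dim G=1,\qquad\mathfrak Fcd\,G=Mcd\,G=2,\qquad gd\,G=\infty .$$

*Proof.* By Agol's theorem [A] the group $\Gamma$ is virtually special. Let $\Gamma_1$ be its quotient by the maximal finite normal subgroup. A special subgroup of finite index is torsion free and so embeds in $\Gamma_1$. Hence $\Gamma_1\in\mathcal C$. We fix a finite generating set of $\Gamma_1$ and use its images to define the word metrics on all quotients.

By induction we construct epimorphisms $\Gamma_1\to\Gamma_2\to\cdots$ of groups in $\mathcal C$, together with normal subgroups $N_i\subset\Gamma_i$ of finite index. Assume that $\Gamma_i$ is already defined.

(a) Apply Proposition 5.2 to $\Gamma_i$, with $r=i$ and with a prime $\ell_i>i$. We obtain an $\ell_i$-affine subgroup $K^i$, a tree $T^i$ and sets $U^i_u$.

(b) Apply Proposition 6.1 to $T^i$, with $n=i+2$. We obtain subgroups $H^i,A^i_1,\dots,A^i_{i+2}$.

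(c) Choose a normal subgroup $N_i$ of finite index in $\Gamma_i$ which lies in $K^i$ and contains no nontrivial element of length $\le i$. For $i>1$ we also require that it lie in the image of $N_{i-1}$.

(d) By Proposition 4.4 choose an epimorphism $\Gamma_i\to\Gamma_{i+1}\in\mathcal C$ whose kernel lies in $N_i$ and which takes $H^i$ to a finite group.

Let $G$ be the direct limit and let $\pi_i:\Gamma_i\to G$ be the natural epimorphisms. By (c) and (d) we have
$$\ker\pi_i\subset N_i\subset K^i .$$

If $G$ were finite, it would be finitely presented, and $\pi_i$ would be an isomorphism for large $i$. So $G$ is infinite. A nontrivial element of $G$ of length $\le i$ survives in the finite quotient $\Gamma_i/N_i$ of $G$. So $G$ is residually finite.

The group $\pi_i(H^i)$ is finite. By Proposition 6.1, any $i+1$ of the groups $\pi_i(A^i_j)$ generate a finite group. All $i+2$ of them generate a subgroup of finite index in $G$, which is infinite. Proposition 2.2 gives $gd\,G\ge i+1$ for every $i$. Thus $gd\,G=\infty$.

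Next we show that the sets $\pi_i(U^i_u)$ form an $\ell_i$-periodic $(i,1)$-cover $\mathcal U_i$ of $G$. We omit the index $i$ from $K$, $U_u$ and $\pi$.

The normal subgroup $\ker\pi$ lies in $K$, so it acts trivially on $\Gamma_i/K$. Hence $\pi(K)$ is $\ell_i$-affine in $G$. It preserves $\mathcal U_i$ by Proposition 5.2(1).

By Proposition 6.1(2) the groups $\pi(K_u)$ are finite. By Proposition 5.2(4) the sets $\pi(U_u)$ are therefore finite. They fall into finitely many $\pi(K)$-orbits, so they are uniformly bounded. Since $\pi$ maps balls onto balls of the same radius, every ball of radius $i$ in $G$ lies in a member of $\mathcal U_i$.

To check the multiplicity, let $g\in\Gamma_i$ and suppose that $\pi(g)\in\pi(U_u)$. Then $g\in mU_u=U_{mu}$ for some $m\in\ker\pi$, and $\pi(U_{mu})=\pi(U_u)$. So every member of $\mathcal U_i$ containing $\pi(g)$ is the image of one of the at most two sets $U_w$ which contain $g$.

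An $(i,1)$-cover is an $(r,1)$-cover for all $r\le i$, and $\ell_i\to\infty$. Hence $as\dim G\le1$, and Theorem 3.2 together with Proposition 2.1 gives
$$\mathfrak Fcd\,G\le Mcd\,G\le2 .$$

These bounds are attained. An infinite finitely generated group has positive asymptotic dimension. If $\mathfrak Fcd\,G\le1$, then tensoring the resolution with $\mathbf Q$ shows that $cd_{\mathbf Q}G\le1$. By Dunwoody's theorem [Du], $G$ then acts on a tree with finite stabilizers. Such a tree is a model for $\underline EG$, which contradicts $gd\,G=\infty$. ∎

Taking for $\Gamma$ the free group of rank two, we obtain the following.

**Corollary 7.2.** *There is a two-generator group $G$ with $\mathfrak Fcd\,G=Mcd\,G=2$ which has no finite dimensional model for $\underline EG$. In particular, the conjecture of Nucinkis is false.*

REMARK. Finiteness of $\mathfrak Fcd\,G$ implies finiteness of the Gorenstein cohomological dimension and of the invariants $silp\,\mathbf ZG$ and $spli\,\mathbf ZG$; see [G-N]. So the same group shows that these weaker conditions, proposed in [T] and [B-D-T], do not characterize the finiteness of $gd\,G$ either.

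## §8 Open problems

**Proper actions.** Kropholler and Mislin conjectured that a group which acts properly on a finite dimensional contractible complex has a finite dimensional model for $\underline EG$; see [G-N]. We do not settle this conjecture. Our argument gives a short resolution, but it does not give such a complex.

**Problem 1.** *Can a group as in Corollary 7.2 act properly on a finite dimensional contractible complex?*

**Problem 2.** *Is $gd\,G$ bounded by a function of $vcd\,G$ for virtually torsion free groups?*

**Finiteness conditions.** Our groups are infinite direct limits, and torsion is introduced at every step of the construction.

**Problem 3.** *Is there a group of type $FP_\infty$ with $\mathfrak Fcd\,G<\infty$ and $gd\,G=\infty$?*

**Problem 4.** *Is there a torsion free group of finite asymptotic dimension and infinite cohomological dimension?*
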